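# Finite-size and thermodynamic magnetization at the tricritical point of a short-range Blume–Capel model in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Blume–Capel model with an exponentially decaying interaction whose range is large but fixed. We construct a tricritical point and determine the asymptotic behavior of the magnetization near it, including the logarithmic corrections. On a torus of side $L$, the total spin divided by $L^{5/2}(\log L)^{1/6}$ converges throughout a three-parameter window to a law with an explicit sextic potential. In infinite volume the rescaled magnetization approaches the set of global minimum points of the same potential. It follows that the tricritical exponents are $1/4$ and $5$, and that first-order transitions accumulate at the tricritical point. We also find the speed of approach beyond which the thermodynamic magnetization no longer estimates the finite-size magnetization. The proofs combine a renormalization group analysis, given in full, with the infrared bound.

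## 1. Introduction

When does the magnetization of an infinite system describe a large finite system close to criticality? Ellis, Machta and Otto [11] answered this question for the Blume–Capel (B–C) model on the complete graph. The two magnetizations are asymptotic if the parameters approach criticality slowly as the system grows, and they are not if the approach is fast. Those authors named short-range systems as the eventual goal.

This paper treats a short-range B–C model near its tricritical point in three dimensions. Three is the physical dimension, and it is also the upper critical dimension for tricritical behavior, so the mean-field formulas acquire logarithmic factors. The interaction decays exponentially on a length scale $R$, which is large and stays fixed in every limit. The results are as follows.

1. *Finite-size scaling* (Theorem 3.1). Throughout the tricritical window, the rescaled spin per site converges, with all moments, to the law with density proportional to $e^{-\mathcal L}$, where
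$$\mathcal L(r)=r^6+tr^4+\Big(s-\frac{t^2}{5}\Big)r^2-kr. \tag{1.1}$$
Here $s$ and $t$ are rescaled linear coordinates in the parameter plane, and $k$ is the rescaled magnetic field.

2. *Equation of state* (Theorems 3.2 and 4.1). In larger volumes and in infinite volume, the rescaled magnetization approaches the global minimum points of $\mathcal L$. In particular, it is asymptotic to a multiple of $(h\log h^{-1})^{1/5}$ on the tricritical isotherm. At distance $\varepsilon$ along a transversal ray in the ordered phase, it is asymptotic to a multiple of $(\varepsilon\log\varepsilon^{-1})^{1/4}$. Its discontinuities accumulate at the tricritical point.

3. *Speed of approach* (Theorem 4.2). The dichotomy of [11] holds with the mean-field thresholds $\alpha_0=2/3$ and $\alpha_0=1/3$. Because of the logarithms, the two magnetizations are asymptotic even at $\alpha=\alpha_0$.

| | Complete graph, $n=L^3$ spins | Torus of side $L$ |
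|---|---|---|
| Spin per site | $n^{-1/6}$ | $L^{-1/2}(\log L)^{1/6}$ |
| Transversal window | $n^{-2/3}$ | $L^{-2}(\log L)^{-1/3}$ |
| Tangential window | $n^{-1/3}$ | $L^{-1}(\log L)^{-4/15}$ |

The logarithmic corrections were predicted in [22, 21]; see [15] for a review and [18] for simulations. Sextic limit laws on the complete graph are proved in [10].

The closest rigorous work is that of Bauerschmidt, Lohmann and Slade [3]. They construct the tricritical point of the weakly coupled $|\varphi|^6$ model on $\mathbb Z^3$ and prove that the two-point function there decays like $|x|^{-1}$. They leave open the general approach to that point, the ordered phase and the relation to first-order transitions. For the nearest-neighbor B–C model, Gunaratnam, Krachun and Panagiotis [13] prove that both continuous and discontinuous transitions occur, without determining the behavior where they meet. For weakly coupled $|\varphi|^4$ models, Lohmann [16] obtains the four-dimensional critical isotherm, Park [19] the torus limit at the critical point, and Michta, Park and Slade [17] the critical window of the hierarchical model.

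Our results require large $R$, and our tori have side a power of 2. We do not prove that the transition is continuous on the other side of the tricritical point, where three-dimensional Ising behavior is expected. When $0$ is the only global minimum point of $\mathcal L$, we show that the rescaled magnetization tends to $0$, but not that it equals $0$.

The paper is organized as follows. Section 2 defines the model. Section 3 states the main theorems, and Section 4 applies them to specific sequences. Section 5 explains the exponents and the origins of the method. Sections 6 and 7 contain the renormalization group analysis, and Sections 8 and 9 derive the main theorems from it.

## 2. The short-range B–C model

Let $L$ be a power of 2, let $\Lambda=(\mathbb Z/L\mathbb Z)^3$, and let $\Delta$ be the nearest-neighbor Laplacian. The matrix $J=(1-R^2\Delta)^{-1}$ has positive, exponentially decaying entries and row sums 1. For $\omega\in\{-1,0,1\}^\Lambda$ put
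$$H_{L,K}(\omega)=\sum_x\omega_x^2-K\sum_{x,y}J_{xy}\omega_x\omega_y,\qquad S_L=\sum_x\omega_x .$$
Replacing $J_{xy}$ by $L^{-3}$ gives the Hamiltonian of [11].

For $\theta=(\beta,K)$ and $h\in\mathbb R$, let $E_{L,\theta,h}$ denote expectation for the probability measure proportional to $\exp(-\beta H_{L,K}+hS_L)$. The *finite-size magnetization* is $E_{L,\theta,0}|S_L/L^3|$. The *thermodynamic magnetization* $m(\theta,h)$ is the right derivative in $h$ of the pressure, which is the limit of $L^{-3}$ times the logarithm of the partition function.

Put $\kappa=\sqrt{2\beta K}$ and $\rho=2/(e^\beta+2)$, and define $u$ by
$$e^{-u(\psi)}=e^{-\psi^2/2}(1-\rho+\rho\cosh\kappa\psi).$$
Up to a change of scale, $u$ is the free-energy functional of [11]. Its Taylor series is $u_2\psi^2+u_4\psi^4+u_6\psi^6+\cdots$, with $u_2=(1-\kappa^2\rho)/2$ and $u_4=\kappa^4\rho(3\rho-1)/24$.

The mean-field tricritical point is $\theta_{\rm mf}=(\log4,\,3/(2\log 4))$, where $\rho=1/3$ and $\kappa^2=3$. The functions $u_2,u_4$ vanish there and form local coordinates, and $u_6=1/120$. Comparing the power series of $e^{\psi^2/2}$ and $\frac23+\frac13\cosh\sqrt3\psi$ shows that $u(\psi)>0$ for $\psi\neq0$ at $\theta_{\rm mf}$. Hence
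$$u(\psi)\ge c\min(\psi^2,\psi^6)\quad\text{at }\theta_{\rm mf}. \tag{2.1}$$

We use the Hubbard–Stratonovich transformation with a free parameter $z>-1$.

**Lemma 2.1.** *Let $a=\sqrt{1+z}/R$ and*
$$Z_0(\phi)=\exp\Big[-\sum_x\big(u(a\phi_x)-\tfrac z2\phi_x\Delta\phi_x\big)\Big].$$
*The spins can be coupled with a field $\phi\in\mathbb R^\Lambda$ whose density is proportional to*
$$\exp\Big[\tfrac12(\phi,\Delta\phi)+\frac{ah}{\kappa}\sum_x\phi_x\Big]Z_0(\phi).$$
*Given $\omega$, the variable $aL^{-3}\sum_x\phi_x$ is normal with mean $\kappa S_L/L^3+h/\kappa$ and variance $L^{-3}$.*

*Proof.* Give $(\omega,\psi)$ the weight $\exp[-\beta\sum\omega_x^2-\frac12(\psi,J^{-1}\psi)+(\psi,\kappa\omega+h/\kappa)]$ and put $\psi=a\phi$. Integration over $\psi$ gives the spin measure, and summation over $\omega$ gives the stated density. Given $\omega$, the field $\psi$ is Gaussian with mean $J(\kappa\omega+h/\kappa)$ and covariance $J$. ∎

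## 3. Main results on the two magnetizations

The theorems involve a point $\theta_*$, a constant $c_R>0$ and two linearly independent linear forms $\tau,\upsilon$ on $\mathbb R^2$. Put
$$\bar m(l)=c_R\,l^{-1/2}(\log l)^{1/6}.$$
We say that $(\theta_n,h_n)$ *has coordinates $(s,t,k)\in\mathbb R^3$ at the lengths $l_n\to\infty$* if
$$\tau(\theta_n-\theta_*)\,l_n^2(\log l_n)^{1/3}\to s,\quad \upsilon(\theta_n-\theta_*)\,l_n(\log l_n)^{4/15}\to t,\quad h_nl_n^3\bar m(l_n)\to k. \tag{3.1}$$
The associated Ginzburg–Landau polynomial is $\mathcal L$ in (1.1), and $\mathcal M$ denotes its set of global minimum points.

*For every sufficiently large $R$ there exist $\theta_*=\theta_{\rm mf}+O(R^{-2})$, $c_R$, $\tau$ and $\upsilon$, with $\tau(0,1)<0$, for which both of the following theorems hold.*

**Theorem 3.1 (inside the window).** *Suppose that $(\theta_n,h_n)$ has coordinates $(s,t,k)$ at the side lengths $L_n$. Then under $E_{L_n,\theta_n,h_n}$, the variable $S_{L_n}/(L_n^3\bar m(L_n))$ converges in distribution, and with all moments, to the law with density proportional to $e^{-\mathcal L(r)}$.*

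**Theorem 3.2 (outside the window).** *Suppose that $(\theta_n,h_n)$ has coordinates $(s,t,k)$ at the lengths $l_n$.*

(a) *If $L_n/l_n\to\infty$, then*
$$E_{L_n,\theta_n,h_n}\operatorname{dist}\Big(\frac{S_{L_n}}{L_n^3\bar m(l_n)},\mathcal M\Big)^2\to0 .$$

(b) $\operatorname{dist}\big(m(\theta_n,h_n)/\bar m(l_n),\mathcal M\big)\to0$.

Every sequence converging to $(\theta_*,0)$, and different from it, has a subsequence with nonzero coordinates at suitable lengths. Thus Theorem 3.2 covers all manners of approach. The next section works out the most important ones.

## 4. Results for specific sequences

We begin with the thermodynamic magnetization.

**Theorem 4.1.** (a) *As $h\downarrow0$,*
$$m(\theta_*,h)\sim\big(c_R^6\,h\log h^{-1}/15\big)^{1/5}.$$
*In particular $m(\theta_*,0)=0$.*

(b) *If $\tau(e)<0$, then as $\varepsilon\downarrow0$,*
$$m(\theta_*+\varepsilon e,0)\sim c_R\big(|\tau(e)|\,\varepsilon\log\varepsilon^{-1}/6\big)^{1/4}.$$

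(c) *For all small $\varepsilon>0$, the restriction of $m(\cdot,0)$ to the line $\upsilon(\theta-\theta_*)=-\varepsilon$ is discontinuous at a point $\theta_\varepsilon$ satisfying*
$$\tau(\theta_\varepsilon-\theta_*)\sim\tfrac9{20}\varepsilon^2(\log\varepsilon^{-1})^{1/5}.$$
*Its oscillation at $\theta_\varepsilon$ is asymptotic to $c_R(\varepsilon/2)^{1/2}(\log\varepsilon^{-1})^{3/10}$.*

*Proof.* We apply Theorem 3.2(b), noting that $m\geq 0$ for $h\ge0$.

For (a), choose $l$ so that $(s,t,k)=(0,0,6)$. Then $\mathcal M=\{1\}$ and $\log l\sim\frac25\log h^{-1}$. For (b), choose $l$ so that $(s,t,k)=(-3,0,0)$. Then $\mathcal M=\{\pm1\}$ and $\log l\sim\frac12\log\varepsilon^{-1}$. In both cases $m\sim\bar m(l)$, which gives the formulas.

For (c), choose $l$ so that $t=-1$. At $s=9/20$ we have $\mathcal L=r^2(r^2-\frac12)^2$. Fix a small $\eta>0$ and consider the segment of the line given by $|s-9/20|\le\eta$. Since Theorem 3.2(b) applies to arbitrary sequences, $m/\bar m(l)$ is uniformly within $o(1)$ of $\{0\}\cup[2^{-1/2},2^{-1/2}+C\eta]$ on this segment. The two ends of the segment correspond to different components of this set. Some point is therefore a limit of points of both kinds. Now let $\eta\to0$ slowly. ∎

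The next theorem is the short-range counterpart of the dichotomy in [11]. As in that paper, the speed is measured in powers of the number of spins.

**Theorem 4.2.** *Let $e\ne0$ satisfy $\tau(e)\le0$, and let $\theta_L=\theta_*+L^{-3\alpha}e$. Put $\alpha_0=2/3$ if $\tau(e)<0$ and $\alpha_0=1/3$ if $\tau(e)=0$.*

(a) *If $0<\alpha\le\alpha_0$, then $E_{L,\theta_L,0}|S_L/L^3|\sim m(\theta_L,0)$.*

(b) *If $\alpha>\alpha_0$, then $E_{L,\theta_L,0}|S_L/L^3|\sim\dfrac{\Gamma(1/3)}{\Gamma(1/6)}\bar m(L)$, whereas $m(\theta_L,0)=o(\bar m(L))$.*

*Proof.* In (a), choose $l$ so that $(s,t)$ is $(-3,0)$ or $(0,\pm1)$. Then $L/l\to\infty$; at $\alpha=\alpha_0$ this is due to the logarithms in (3.1). The quadratic coefficient of $\mathcal L$ is negative, so $\mathcal M=\{\pm\bar r\}$ with $\bar r>0$. By Theorem 3.2, both magnetizations are asymptotic to $\bar r\,\bar m(l)$.

In (b) the coordinates at the lengths $L$ are $(0,0,0)$. Apply Theorems 3.1 and 3.2(b). ∎

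## 5. The theory of finite-size scaling

This section is motivation only. At and above the upper critical dimension, finite-size scaling on a torus is expected to be governed by the constant mode of the field [5]. Suppose that the fluctuations on lengths below $l$ have been integrated out. With $\phi$ measured in units of $l^{-1/2}$, a cube of side $l$ then carries a potential $g\phi^6+\lambda\phi^4+\nu\phi^2$. In a time variable proportional to $\log l$, the couplings follow
$$\dot g=-1200g^2,\qquad (\lambda/l)^{\boldsymbol\cdot}=-480g\,(\lambda/l),\qquad(\nu/l^2)^{\boldsymbol\cdot}=-48(\lambda/l)^2 .$$
Hence $g\asymp1/\log l$ and $\lambda\propto lg^{2/5}$, and $\nu$ receives the contribution $-\lambda^2/(5g)$. The three terms of the potential are of order one when $\phi\asymp g^{-1/6}$, $\lambda\asymp g^{2/3}$ and $\nu\asymp g^{1/3}$. This explains (1.1) and (3.1). Equations of this kind are classical [22, 21, 15].

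We justify them with a polymer expansion in the tradition of Brydges and Yau [9, 6]. The use of two field scales, the form of the norms and weights, and the redistribution of local terms between polymers are adapted from [7, 8, 1]. The decomposition of the covariance by polynomials follows the idea of [2]. No estimate from those papers is assumed.

We stop the expansion when the three terms become comparable. At that length the remaining fluctuations are smaller than the field by a factor of order $g^{1/6}$. The infrared bound then forces the magnetization toward a minimum point, as it does in the work of Biskup, Chayes and Crawford [4] on models close to mean-field theory. This gives access to the ordered phase without an expansion around its pure states.

## 6. A single renormalization step

The main result of this section is Proposition 6.4. We choose constants in the order $b,A,\delta,\ell_0,c_*,R$. The constant $\delta$ is small, the others are large, and $b$ and $\ell_0$ are powers of 2. The letters $c,C$ denote absolute constants, and $C'$ may depend on $b$ and $A$. Constants in $O(\cdot)$ may depend on $b,A,\delta,\ell_0,c_*$, but not on $R$, $L$ or the scale.

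### Covariances

Write the symbol of $-\Delta$ as $\Omega(p)=12\sin^2\vartheta$, and put
$$\pi_j=\Big(\frac{\sin b^j\vartheta}{b^j\sin\vartheta}\Big)^{20},\qquad \hat C_{>j}=\frac{\pi_j}{\Omega},\qquad C_{j+1}=C_{>j}-C_{>j+1}.$$
Each $\pi_j$ is a polynomial in $\Omega$ of degree less than $10b^j$, equal to 1 at $\Omega=0$, and $1=\pi_0\ge\pi_1\ge\dots\ge0$. Hence $C_{j+1}$ is a covariance of range less than $10b^{j+1}$, and
$$\hat C_{>j}=O\big(|p|^{-2}(1+b^j|p|)^{-20}\big),\qquad \hat C_{j+1}=O\big(b^{2j}(1+b^j|p|)^{-20}\big). \tag{6.1}$$
At scale $j$, the letters $\zeta$ and $\xi$ denote centered Gaussian fields with covariances $C_{j+1}$ and $C_{>j}$. On the torus the zero mode of $\xi$ is omitted.

On $\mathbb Z^3$ put
$$\gamma_j=\sum_x\big(C_{>j}(x)^3-C_{>j+1}(x)^3\big).$$
By (6.1) and dominated convergence, $b^jC_{>j}(\lfloor b^jy\rfloor)$ converges locally uniformly in $y$. Thus $\gamma_j$, a Riemann sum over a fixed compact set, has a limit $\gamma$. Products of positive definite functions are positive definite, so $\gamma_j\ge\sum_xC_{j+1}(x)^3$. The last sum and its limit are positive, because the corresponding Fourier transforms are nonnegative, continuous and positive at $0$. Hence $\inf_j\gamma_j>0$.

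Define
$$\bar g_0=\frac1{120R^6},\qquad \frac1{\bar g_{j+1}}=\frac1{\bar g_j}+1200\gamma_j,\qquad\text{so that}\quad \bar g_j\sim\frac1{1200\gamma j},$$
and
$$\ell_j=\ell_0b^j,\qquad \sigma_j=c_*\ell_j^{-1/2},\qquad M_j=\ell_j^{-1/2}\bar g_j^{-1/6},\qquad\epsilon_j=\sigma_j/M_j .$$
Here $\sigma_j$ is the size of the fluctuations, and $M_j$ is the size of a field at which the sextic term matters. We usually omit $j$ and write $+$ for $j+1$. We work on $\mathbb Z^3$, or on a torus whose side is at least 128 times every $\ell_j$ under consideration.

### Polymers and norms

Pave the lattice with *blocks*, which are cubes of side $\ell$, with the pavings nested as $j$ varies. A *polymer* $X$ is a finite union of blocks, and $|X|$ is their number. Two sets *touch* if their sup-distance is at most 1, and connectedness refers to this relation. A connected polymer is *small* if $|X|\le32$ and *large* otherwise. Let $\bar X$ be the smallest polymer of the next scale containing $X$, and let $B^*$ be the cube of $65^3$ blocks centered at the block $B$. For $b\ge128$,
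$$|\overline{B^*}|\le8,\qquad |\bar X|\le|X|/2\quad\text{for large }X. \tag{6.2}$$
To see the second bound, cut a tour of a spanning tree of $X$ into pieces of $b$ blocks. This gives $|\bar X|\le8(1+2|X|/b)$.

Let $\|f\|_B$ be the maximum of $\ell^{|\alpha|}|\nabla^\alpha f_x|$ over forward differences of order $|\alpha|\le3$ and over $x$ in the 27 blocks touching $B$. Let $|f|_B$ be the same maximum restricted to orders 2 and 3, and let $\|f\|_X=\max_{B\subset X}\|f\|_B$. For a polymer $X$ and a set of sites $Y$ put
$$\Gamma(X)=M^{-2}\sum_{B\subset X}|\phi|_B^2,\qquad \Sigma(Y)=M^{-2}\ell^{-3}\sum_{x\in Y}\phi_x^2,$$
$$G(X,\phi)=e^{\Gamma(X)-\Sigma(X)},\qquad \Xi(X)=\exp\Big(\sigma^{-2}\sum_{B\subset X}\|\zeta\|_B^2\Big).$$
Near $B$ the field differs from an affine function by at most $C|\phi|_B$, so
$$\|\phi\|_B^2\le CM^2\big(\Gamma(B)+\Sigma(B)\big). \tag{6.3}$$
If $X$ is contained in a polymer $U$ of the next scale, the definitions give
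$$\Gamma(X)\le4b^{-2}\Gamma_+(U),\qquad\Sigma(X)\ge b^2\Sigma_+(X),\qquad G(X,\phi+\zeta)\le e^{2\Gamma(X)-\Sigma(X)/2}\,\Xi(X)^{1/2}. \tag{6.4}$$

For a smooth function $F$ of the field within distance 1 of $X$, put
$$\|F\|_{\phi,\varrho}=\sum_{n=0}^{18}\frac{\varrho^n}{n!}\sup_{\|f_i\|_X\le1}|D^nF(\phi)(f_1,\dots,f_n)|,\qquad\varrho\in\{\sigma,M\}.$$
These seminorms are submultiplicative and do not increase on passing to the next scale. Let $\operatorname{Tay}F$ be the Taylor polynomial of degree 17 at $0$. Taylor's formula gives
$$\|F-\operatorname{Tay}F\|_{\zeta,\sigma}\le C\epsilon^{18}(1+\|\zeta\|_X/\sigma)^{18}\sup_{0\le\vartheta\le1}\|F\|_{\vartheta\zeta,M}. \tag{6.5}$$

**Lemma 6.1.** *We have $E\,\Xi(X)\le2^{|X|}$ and $E\|\xi\|_B^2\le\sigma^2$. On the torus, with $\Gamma$ evaluated at $\xi$, we have $Ee^{\Gamma(\Lambda)}\le e^{\epsilon^2|\Lambda|}$.*

*Proof.* By the discrete Sobolev inequality, $\|f\|_B^2$ is at most $C\ell^{-3}\sum\ell^{2|\alpha|}|\nabla^\alpha f_x|^2$, summed over $|\alpha|\le6$ and over $x$ within distance $2\ell$ of $B$. For $|f|_B^2$ only orders $|\alpha|\ge2$ are needed. With (6.1) this gives the second assertion for large $c_*$.

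Now sum these quadratic forms over $B\subset X$ and conjugate by the square root of the covariance. By (6.1), the resulting operator $\mathcal Q$ has norm $O(1/\ell)$ and trace $O(|X|/\ell)$. This holds both for $\|\zeta\|_B^2$ and for $|\xi|_B^2$. Finally, $\det(1-2\mathcal Q/\varrho^2)^{-1/2}\le\exp(2\operatorname{tr}\mathcal Q/\varrho^2)$ when $\|\mathcal Q\|\le\varrho^2/4$. ∎

**Lemma 6.2.** *Let $Y\subset X$, $\varphi=\phi/M$ and*
$$F=\ell^{-3}\sum_{x\in Y}\big(a_6\varphi_x^6+a_4\varphi_x^4+a_2\varphi_x^2+a_0+a'\ell^2\varphi_x\Delta\varphi_x\big),$$
*where $|a_6-1|\le2/3$ and the other complex coefficients have modulus at most 2. For $0\le\vartheta\le1$,*
$$\|e^{-\vartheta F}\|_{\phi,M}\le C^{|X|}e^{\Gamma(X)/4-2\vartheta\Sigma(Y)} .$$
*The same bound holds with 19 derivatives in the seminorm.*

*Proof.* Add to $\varphi$ a complex field with $\|f\|_X\le1$. For $x\in B$, the real part of the summand is at least
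$$\tfrac14\varphi_x^6-C-C(1+|\varphi_x|)(1+|\varphi|_B)\ge2\varphi_x^2-\tfrac14|\varphi|_B^2-C .$$
Sum over $Y$ and apply Cauchy's estimates. ∎

The *relevant jet* of an even function $F$ consists of the values $D^nF(0)(f_1,\dots,f_n)$ at polynomials $f_i$ with $n/2+\sum\deg f_i\le3$. If it vanishes, it still vanishes after $F$ is multiplied by an even function.

**Lemma 6.3.** *Let $F$ be an even function on $B^*$ with vanishing relevant jet, and let $U=\overline{B^*}$. Then $\|F\|^+_{0,\sigma_+}\le Cb^{-4}\|F\|_{0,\sigma}$ and*
$$\|F\|^+_{\phi,M_+}\le Cb^{-4}(1+\|\phi\|^+_U/M_+)^8\sup_{0\le\vartheta\le1}\|F\|_{\vartheta\phi,M}.$$

*Proof.* Let $\|f\|_U^+\le\varrho_+$. Newton's interpolation formula gives $f=f^0+f^1+f^2+f^3$ near $B^*$, where $f^i$ is a polynomial of degree at most $i$ for $i\le2$, and $\|f^i\|_{B^*}\le Cb^{-i-1/2}\varrho$ for $i\le3$.

Expand each argument of $D^nF(0)$ in this way. Only even $n$ occur, and the terms with $n/2+\sum i\le3$ vanish. Every other term gains a factor $Cb^{-4}$. This proves both bounds at $\phi=0$.

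At any $\phi$, the derivatives of order $n\ge8$ gain $(M_+/M)^n\le Cb^{-4}$. Taylor's formula to order 8 handles the lower derivatives. ∎

### The renormalization map

For $v=(g,\lambda,\nu,z)\in\mathbb C^4$, with the maximum norm $|v|$, put
$$V[v](Y)=\sum_{x\in Y}{:}\,g\phi_x^6+\ell^{-1}\lambda\phi_x^4+\ell^{-2}\nu\phi_x^2-\tfrac z2\phi_x\Delta\phi_x\,{:}\,,\qquad I(B)=e^{-V[v](B)} .$$
The Wick ordering refers to $C_{>j}$ on $\mathbb Z^3$. Write $\mathsf EF(\phi)=EF(\phi+\zeta)$. Then $\mathsf EV[v]=V_+[Tv]$, where $T=\operatorname{diag}(1,b,b^2,1)$.

An *activity* $Q$ assigns to each connected polymer $X$ a smooth even function $Q(X)$ of the field within distance 1 of $X$. We require invariance under the lattice automorphisms that preserve the paving. Put
$$\|Q\|=\sup_{X,\phi}A^{(|X|-8)_+}\frac{\|Q(X)\|_{\phi,M}}{G(X,\phi)},\qquad q=\epsilon^{18}+\sup_XA^{(|X|-8)_+}\|Q(X)\|_{0,\sigma}.$$
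On the torus let
$$Z[v,Q]=\sum I^{\Lambda\setminus\cup X_i}\prod_iQ(X_i).$$
The sum is over sets of mutually nontouching connected polymers, and $I^X=\prod_{B\subset X}I(B)$. We call $(v,Q)$ *admissible* if
$$|g-\bar g|\le\bar g/2,\quad b|\lambda|\le\bar g^{2/3},\quad b^2|\nu|\le\bar g^{1/3},\quad|z|\le\bar g^{1/2},\quad\|Q\|\le\delta,\quad q\le\bar g^{1/3}.$$

We first define the new couplings. Let $\bar I(B)=e^{-\mathsf EV(B)}$ and
$$\Phi(B)=\sum_{x\in B}\Delta(\phi^2)_x=\sum_{B'}\Phi(B,B').$$
Here $B'$ runs over the six blocks sharing a face with $B$, and $\Phi(B,B')$ is the sum of $\phi_y^2-\phi_x^2$ over neighbors $x\in B$, $y\in B'$. Note that $\Phi(B,B')=-\Phi(B',B)$.

Suppose that an even function $F$ has the symmetries of the cube $B$, and center the coordinates there. Its relevant jet is then determined by six numbers: the derivatives of orders $0,2,4,6$ in the constant direction, $D^2F(0)(1,x_1^2)$ and $D^2F(0)(x_1,x_1)$. These are matched, through a triangular system, by a unique function of the form
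$$W(B)=w_0+V_+[Tv'](B)+w_1\Phi(B).$$
We take $W(B)$ to match
$$\sum_{X\supset B,\ X\text{ small}}|X|^{-1}\bar I^{-X}\mathsf EQ(X).$$
By Lemma 6.1, (6.4) and (6.5), each of the three terms of $W(B)$ has $\|\cdot\|_{0,M}\le C\|Q\|$ and $\|\cdot\|_{0,\sigma}\le Cq$. The same is true of $w_1\Phi(B,B')$. Put
$$v_+=T(v-v'),\qquad\tilde I(B)=e^{w_0-V_+[v_+](B)}=\bar I(B)e^{W(B)-w_1\Phi(B)} .$$
For small $\delta$, Lemma 6.2 applies to $I$, $\bar I$ and $\tilde I$, and to the linear interpolations of their exponents. It also applies to $\tilde I$ at the next scale.

To define the new activity we use four types of *particles*.

| Type | Label | Body | Weight | Hull |
|---|---|---|---|---|
| 1 | small $X$, block $B\subset X$ | $X$ | $Q(X,\phi+\zeta)/\lvert X\rvert$ | $\overline{B^*}$ |
| 2 | large $X$ | $X$ | $Q(X,\phi+\zeta)$ | $\bar X$ |
| 3 | $B$ | $B$ | $I(B,\phi+\zeta)-\tilde I(B)(1+w_1\Phi(B))$ | $\overline{B^*}$ |
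| 4 | $(B,B')$ | $B$ | $w_1\Phi(B,B')\tilde I(B)$ | $\overline{B\cup B'}$ |

A *family* is a set of particles with disjoint bodies in which no two bodies of types 1 or 2 touch. Put
$$Q_+(U)=e^{-b^3w_0|U|}\sum\tilde I^{\,U\setminus\text{bodies}}\;E\prod\text{weights}, \tag{6.6}$$
where the sum is over the families whose hulls have union $U$.

The function $I(B,\phi+\zeta)$ equals $\tilde I(B)$ plus the weights of types 3 and 4 with body $B$. Also, (6.6) factorizes over the components of $U$, since hulls are connected and $\zeta$ has range less than $\ell_+/2$. Therefore
$$\mathsf EZ[v,Q]=\text{const}\cdot Z_+[v_+,Q_+]. \tag{6.7}$$
The construction is local. Hence under iteration the couplings, and the activities of small polymers, are the same on the torus as on $\mathbb Z^3$.

The second-order flow is simplest in terms of corrected couplings. For a local polynomial $P$, let $\operatorname{cf}P=(g,\lambda,\nu,z)$ be defined as follows. On constant fields, the coefficients of degrees $6,4,2$ in $P$ are $g,\ell^{-1}\lambda,\ell^{-2}\nu$, and
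$$z=-\tfrac12\sum_{x,y}(x_1-y_1)^2\,\partial_x\partial_yP(0).$$
The map $\operatorname{cf}$ is linear and unchanged by translations of $P$, and $\operatorname{cf}_+=T\operatorname{cf}$. On $\mathbb Z^3$ put
$$[F]=\operatorname{cf}E(\operatorname{Tay}F)(\cdot+\xi),\qquad\hat v=v-\ell^{-3}\sum_{X\supset B}|X|^{-1}[Q(X)].$$
Then $[V[v](B)]=\ell^3v$ and $[\Phi(B)]=0$. For a function $F$ on a connected polymer $X$, we have $[F]=O(\ell^3|X|^3\|F\|_{0,\sigma})$.

**Proposition 6.4.** *Let $(v,Q)$ be admissible.*

(a) $\|Q_+\|\le\frac12\|Q\|+C'\epsilon$. *Also $g'=O(\bar g\|Q\|)$ and $\lambda'=O(\bar g^{2/3}\|Q\|)$.*

(b) $q_+\le\frac12q+O(|v|^2)$. *Also $v'=O(q)$ and $\hat v-v=O(q)$.*

(c) $\hat v_+=T(\hat v-\mathcal B(\hat v))+O(|v|^3+|v|q+q^2)$, *where $\mathcal B$ is a real quadratic map of the form*
$$\begin{aligned}\mathcal B_g&=1200\gamma_jg^2+\{g\lambda,\,g\nu,\,\lambda^2\},&\mathcal B_\lambda&=480\gamma_jg\lambda+\{g^2,\,g\nu,\,gz,\,\lambda^2,\,\lambda\nu\},\\ \mathcal B_\nu&=48\gamma_j\lambda^2+\{g^2,\,g\lambda,\,\lambda z,\,\lambda\nu,\,\nu^2\},&\mathcal B_z&=\{g^2,\,\lambda^2,\,\nu^2,\,\nu z\}.\end{aligned}$$
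*Braces denote linear combinations with coefficients $O(1)$.*

*Proof.* The bounds on $v'$ and $\hat v-v$ follow from the bounds on $W$ and $[F]$ above. We estimate $Q_+$ in four steps.

*Step 1: the weights.* For a particle with body $X$, let
$$\mathcal W=A^{-(|X|-8)_+}e^{2\Gamma(X)-\Sigma(X)/2}\,\Xi(X).$$
In the seminorm $\|\cdot\|_{\phi,M}$, weights of types 1, 2 and 4 are at most $C\|Q\|\mathcal W$. This follows from (6.4) and Lemma 6.2, with polynomial factors absorbed by (6.3). A weight of type 3 equals
$$\big(I(B,\phi+\zeta)-\bar I(B)\big)-\bar I(B)W(B) \tag{6.8}$$
up to an error at most $C\|Q\|^2\mathcal W$. The first difference is at most $C\epsilon\mathcal W$. To see this, apply the mean value theorem in $\zeta$ and note that the Wick constants are at most $C\epsilon^2$ in units of $M$. So a weight of type 3 is at most $C(\|Q\|+\epsilon)\mathcal W$.

In the seminorm $\|\cdot\|_{0,\sigma}$, (6.5) and the bounds on $W$ give $Cq\mathcal W$ for types 1, 2 and 4. For type 3, expand the exponentials and bound the remainders by Lemma 6.2. With $\mathcal E=|v|^3+|v|q+q^2$, this gives
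$$\begin{aligned}\text{weight}&=\mathsf EV(B)-V(B,\phi+\zeta)+O(|v|^2+q)\mathcal W,\\ E(\text{weight})&=\tfrac12\operatorname{Var}V(B,\phi+\zeta)-W(B)+O(\mathcal E).\end{aligned} \tag{6.9}$$
In particular the weight is $O(|v|+q)\mathcal W$.

*Step 2: summation over families.* Let the weights of a family be bounded by $\alpha_i\mathcal W_i$. Use Lemma 6.2 at the next scale, (6.4) and Lemma 6.1. The family then contributes to $A^{|U|}\|Q_+(U)\|^+_{\phi,M_+}/G_+(U,\phi)$ at most
$$e^{-|U|}\prod_i\alpha_i\Big(2^{|X_i|}A^{8-|X_i|}(CA)^{|\text{hull}_i|}\Big).$$
At most $C^n$ connected polymers of $n$ blocks contain a given block. By (6.2), the sum of the parenthesis over the particles of type 2 in $U$ is at most $b^3|U|\sum_{n>32}C^nA^{8-n/2}$. Its sum over all particles in $U$ is at most $C'|U|$.

Hence, for large $A$, the families consisting of one particle of type 2 contribute at most $\|Q\|/8$. If every $\alpha_i\le\alpha\le1/C'$, the families with at least $p$ particles contribute at most
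$$e^{-|U|}\sum_{n\ge p}\frac{(C'\alpha|U|)^n}{n!}\le(C'\alpha)^p .$$
The same estimates hold for $\|\cdot\|_{0,\sigma}$, with $q$ in place of $\|Q\|$.

*Step 3: the remaining single particles.* Those of type 4 cancel in pairs, by the antisymmetry of $\Phi(B,B')$. Those of types 1 and 3 give $\sum\tilde I^{U\setminus B^*}F_B$, summed over the at most $8b^3$ blocks with $\overline{B^*}=U$. Replacing $\tilde I$ by $\bar I$ in $F_B$ and using (6.8), we find that $F_B$ is close to
$$F_B^0=\sum_{X\supset B,\ X\text{ small}}|X|^{-1}\bar I^{B^*\setminus X}\mathsf EQ(X)-\bar I^{B^*}W(B).$$
More precisely, Step 1 gives
$$\|F^0_B\|_{\phi,M}\le C\|Q\|e^{2\Gamma(B^*)},\qquad\|F_B-F^0_B\|_{\phi,M}\le C(\epsilon+\|Q\|^2)e^{2\Gamma(B^*)} .$$
The corresponding bounds in $\|\cdot\|_{0,\sigma}$ are $Cq$ and $O((|v|+q)^2)$.

By the choice of $W$, the relevant jet of $F^0_B$ vanishes, so Lemma 6.3 applies to it. By (6.3), $\Sigma_+(B^*)\le Cb^{-3}(\Gamma_+(U)+\Sigma_+(U))$. Therefore, for large $b$,
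$$\|\tilde I^{U\setminus B^*}\|^+_{\phi,M_+}(1+\|\phi\|^+_U/M_+)^8e^{2\Gamma(B^*)}\le CG_+(U,\phi).$$
These particles thus contribute at most $Cb^{-1}\|Q\|+C'(\epsilon+\|Q\|^2)$ to $\|Q_+\|$, and at most $Cb^{-1}q+O((|v|+q)^2)$ to $q_+$. Together with Step 2, this proves (a) and (b).

*Step 4: second order.* By Step 2 and (6.9), up to an error $O(\mathcal E)A^{-|U|}$ in $\|\cdot\|^+_{0,\sigma_+}$, the function $Q_+(U)$ is the sum of the following terms whose hulls have union $U$:

- the expected weights of types 1 and 2;
- the terms $-W(B)$;
- the terms $\frac12\operatorname{Cov}(V(B),V(B'))$ for ordered pairs of blocks, including $B=B'$.

Pairs whose hulls do not touch have covariance zero. Apply $[\,\cdot\,]_+$ and take the average per site. By (6.5) we may replace $[\mathsf EQ(X)]_+$ by $T[Q(X)]$, at a total cost $O(\epsilon^{18})=O(|v|^3)$. Writing $V_y$ for $V[v](\{y\},\phi+\zeta)$, we obtain
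$$v_+-\hat v_+=T\big(v-\hat v-v'+\mathcal B(v)\big)+O(\mathcal E),\qquad T\mathcal B(v):=\tfrac12\sum_y[\operatorname{Cov}(V_0,V_y)]_+ .$$
Since $v_+=T(v-v')$ and $\mathcal B(v)=\mathcal B(\hat v)+O(\mathcal E)$, this is the recursion in (c).

It remains to compute $\mathcal B$. Let $P(\phi)=g\phi^6+\ell^{-1}\lambda\phi^4+\ell^{-2}\nu\phi^2$. If $z=0$, the law of total covariance and Wick's formula give
$$\mathcal B(v)=\frac12\sum_y\sum_{n\ge1}\frac{C_{>j}(y)^n-C_{>j+1}(y)^n}{n!}\operatorname{cf}\big(P^{(n)}(\phi_0)P^{(n)}(\phi_y)\big).$$
On constant fields the term $n=3$ is $\frac{\gamma_j}{12}(120g\phi^3+24\ell^{-1}\lambda\phi)^2$. This gives the three explicit coefficients, and counting degrees gives the other monomials.

For $z\ne0$, sum by parts. In the term $n=1$, the factor $P'(\phi_x)$ becomes $P'(\phi_x)-z\Delta\phi_x$, which adds only $\nu z$ to $\mathcal B_z$. The term $n=2$ gains a constant and a multiple of $zP''(\phi_x)$, which adds $gz$ to $\mathcal B_\lambda$ and $\lambda z$ to $\mathcal B_\nu$. All coefficients are $O(1)$ by (6.1). ∎

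## 7. The tricritical point and the flow near it

In this section we iterate Proposition 6.4. We first write $Z_0$ in polymer form, then construct $\theta_*$, and finally follow the trajectories that start near $\theta_*$.

Replace $u$ by its Taylor polynomial of degree 6 in the exponent of $Z_0$. Up to an additive constant the result is $-V[v_0](\Lambda)$, and this defines $v_0$. We have $g_0=a^6u_6$, $z_0=z$ and
$$(\ell_0^{-2}a^{-2}\nu_0,\ \ell_0^{-1}a^{-4}\lambda_0)=(u_2,u_4)+O(R^{-2})$$
in a fixed complex neighborhood of $\theta_{\rm mf}$. We may therefore use $(\lambda_0,\nu_0)$ as holomorphic coordinates for $\theta$. We restrict to complex $|\lambda_0|,|\nu_0|\le\bar g_0$ and real $|z|\le2\bar g_0^{0.95}$. In this region $\theta=\theta_{\rm mf}+O(R^{-2})$.

**Lemma 7.1.** *We have $Z_0=\mathrm{const}\cdot Z[v_0,Q_0]$, where $\|Q_0\|\le\delta$ and $q_0=O(\bar g_0^{4/3})$.*

*Proof.* Let $F(B)$ be the factor of $Z_0$ belonging to $B$, normalized to agree with $I(B)$ at $\phi=0$. Put $Q_0(X)=\prod_{B\subset X}(F(B)-I(B))$. The two exponents differ by terms of order at least 8 in $a\phi$. Hence $q_0=O(R^{-8})=O(\bar g_0^{4/3})$.

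For real $\psi$ and small real $\psi'$ we have, uniformly as $R\to\infty$,
$$|e^{-u(\psi+i\psi')}|\le\exp\big(-c\min(\psi^2,\psi^6)+C\psi'^6+o(1)\big).$$
For small $\psi$ this follows from Taylor's formula. For other $\psi$ it follows from (2.1) and $|\cosh w|\le\cosh\operatorname{Re}w$.

Since $aM_0\asymp\ell_0^{-1/2}$, the proof of Lemma 6.2 applies to $F(B)$ when $\ell_0$ and then $R$ are large. By (6.3),
$$\|F(B)-I(B)\|_{\phi,M}\le CG(B,\phi)e^{-c\|\phi\|_B^2/M^2}.$$
On any bounded set of complex values of $\phi/M$, the two exponents differ by at most a constant times $\ell_0^{-1}$. Cauchy's estimates on such a set, together with the last display outside it, give $\|F(B)-I(B)\|_{\phi,M}\le(\delta/A)G(B,\phi)$ for large $\ell_0$. ∎

Call the initial data *regular up to $j$* if
$$|\hat\lambda_i|,|\hat\nu_i|\le2\bar g_i^{1.1},\qquad|\hat z_i|\le2\bar g_i^{0.95}\qquad(i\le j).$$
For large $R$, induction with Proposition 6.4 shows that $(v_i,Q_i)$ is then admissible for $i\le j$. It also shows that, for $i\le j+1$,
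$$\|Q_i\|\le2^{-i}\delta+O(\epsilon_i),\qquad q_i=O(2^{-i}\bar g_0^{4/3}+\bar g_i^{1.9})\le\bar g_i^{1.3},\qquad|\hat g_i/\bar g_i-1|\le\tfrac14, \tag{7.1}$$
and that, for $i\le j$,
$$\hat v_{i+1}=T\big(\hat v_i-\mathcal B(\hat v_i)\big)+O(\bar g_i^{2.25}). \tag{7.2}$$
For the last bound in (7.1), note that (7.2) gives
$$1/\hat g_{i+1}=1/\hat g_i+1200\gamma_i+O(\bar g_i^{0.1}),$$
while $\hat g_0/\bar g_0\to1$ as $R\to\infty$. The same relation shows that $\hat g_j/\bar g_j\to1$ as $j\to\infty$, uniformly over data regular up to $j$.

By dominated convergence, the couplings are continuous in $(\theta,z)$ and holomorphic in $\theta$. They are real when the data are real.

**Proposition 7.2.** *There exist real data $(\theta_*,z_*)$ for which $|\hat\lambda_j|,|\hat\nu_j|\le\bar g_j^{1.1}$ and $|\hat z_j|\le\bar g_j^{0.95}$ for all $j$.*

*Proof.* Let $w_j=(\hat\lambda_j\bar g_j^{-1.1},\hat\nu_j\bar g_j^{-1.1},\hat z_j\bar g_j^{-0.95})$. Let $w_{-1}$ be one half of the same vector formed from $v_0$. We use $w_{-1}\in[-1,1]^3$ as the parameter.

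As long as $w_{-1},\dots,w_j$ lie in this cube, we have $w_{j+1}=\Theta_jw_j+e_j$. Here $\Theta_{-1}=2$, and for $j\ge0$ the matrix $\Theta_j$ is diagonal, with entries at least $b$, $b^2$ and $1+1000\gamma_j\bar g_j$. The vector $e_{-1}$ and the first two components of $e_j$ are uniformly small. By the form of $\mathcal B_z$, the third component is $O(\bar g_j^{1.05})$. So $|e_j|\le\Theta_j-1$ componentwise.

Extend each $e_j$ continuously to the whole cube, keeping this bound. The series
$$w_j'=-\sum_{i\ge j}(\Theta_j\cdots\Theta_i)^{-1}e_i$$
converge uniformly, and by telescoping they take values in the cube. Brouwer's theorem gives a parameter with $w'_{-1}=w_{-1}$. By induction, $w_j=w_j'$ for all $j$. ∎

Fix $z=z_*$ from now on, and mark the trajectory of $\theta_*$ with a star. Solving (7.2) backward gives
$$\hat\lambda^*_j,\ \hat\nu^*_j=O(\bar g_j^{1.9}). \tag{7.3}$$

**Proposition 7.3.** *There exist linearly independent linear forms $\tau,\upsilon$, with $\tau(0,1)<0$, that have the following property. Let $N\to\infty$, and let real parameters $\theta$ satisfy the first two limits in (3.1) at the lengths $\ell_N$, with $|s|,|t|\le1/2$. Then eventually $(v_j,Q_j)$ is admissible for all $j<N$, and*
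$$\|Q_N\|\to0,\qquad\Big(\frac{g_N}{\bar g_N},\ \frac{\lambda_N}{\bar g_N^{2/3}},\ \frac{\nu_N}{\bar g_N^{1/3}},\ \frac{z_N}{\bar g_N^{1/3}}\Big)\to\Big(1,\ t,\ s-\frac{t^2}5,\ 0\Big).$$
*This holds uniformly over tori with $L\ge128\ell_N$.*

*Proof. Step 1: holomorphic coordinates.* Put $d_j=(\hat\lambda_j-\hat\lambda^*_j,\hat\nu_j-\hat\nu_j^*)$. Let $\mathcal D_j$ be the set of complex $\theta$ with $|d_i|<\bar g_i^{1.1}$ for all $i\le j$. We prove three assertions by induction:

- the points of $\mathcal D_j$ are regular up to $j$;
- $d_j$ maps $\mathcal D_j$ biholomorphically onto the polydisc of radius $\bar g_j^{1.1}$;
- on $\mathcal D_j$,
$$|\hat g_j-\hat g^*_j|+|\hat z_j-\hat z_j^*|=O(\bar g_j^{4/3}). \tag{7.4}$$

For $j=0$ they follow from Lemma 7.1, Cauchy's estimates and $u_6=1/120+O(R^{-2})$.

Assume them up to $j$. By (7.2),
$$d_{j+1}=\operatorname{diag}(b,b^2)\big(d_j+F_j(d_j)\big),$$
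where $F_j$ is holomorphic, vanishes at $0$, and is $O(\bar g_j^{1.9})$. The Schwarz lemma gives $|d_{j+1}|\ge\frac b2|d_j|$. On the polydisc of half the radius we have $DF_j=O(\bar g_j^{0.8})$. The contraction principle now gives the second assertion for $j+1$.

The initial values of $\hat g$ and $\hat z$ are holomorphic on $\mathcal D_0$, with oscillation $O(\bar g_0^{4/3})$. Their increments at step $i$ are holomorphic on $\mathcal D_i$ and are $O(\bar g_i^{4/3})$. By the Schwarz lemma, on $\mathcal D_{j+1}$ each of these differs from its starred value by $O(\bar g_i^{4/3}(2/b)^{j+1-i})$. Summation gives (7.4) for $j+1$, and regularity follows.

*Step 2: normal form.* By (7.4), we may replace $\hat g,\hat z$ by $\hat g^*,\hat z^*$ inside $\mathcal B$ in (7.2). Subtract the starred equation. The remainder is a holomorphic function of $d_j$ that vanishes at $0$ and is $O(\bar g_j^{2.25})$. By Cauchy's estimates, it is a linear map of norm $O(\bar g_j^{1.15})$ plus $O(\bar g_j^{0.05}|d_j|^2)$.

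The linear part of $d\mapsto d+F_j(d)$ therefore has real entries
$$a_{11}=1-480\gamma_j\hat g_j^*+O(\bar g_j^{1.1}),\qquad a_{22}=1+O(\bar g_j^{1.1}),\qquad a_{12},a_{21}=O(\bar g_j^{0.95}).$$
The backward recursion
$$\varsigma_j=\frac{a_{11}\varsigma_{j+1}-ba_{21}}{ba_{22}-a_{12}\varsigma_{j+1}}$$
is a contraction and has a real solution $\varsigma_j=O(\bar g_j^{0.95})$. The lines of slope $\varsigma_j$ are invariant under the linearized flow. Write $d_j=(y_j,\mu_j+\varsigma_jy_j)$. Then
$$\begin{aligned}y_{j+1}&=b\big[p_jy_j+O(|\mu_j|+|y_j|^2)\big],\\ \mu_{j+1}&=b^2\big[p_j'\mu_j-(48\gamma_j+O(\bar g_j^{0.05}))y_j^2+O(|\mu_j|^2+|\mu_jy_j|)\big].\end{aligned} \tag{7.5}$$
The numbers $p_j=1-480\gamma_j\hat g^*_j+O(\bar g_j^{1.1})$ and $p_j'=1+O(\bar g_j^{1.1})$ do not depend on $\theta$.

From here on $R$ is fixed, and constants may depend on it. Let $\Pi_j=\prod_{i<j}p_i$ and $\Pi_j'=\prod_{i<j}p_i'$. We have $\sum\bar g_j^{1.1}<\infty$ and
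$$\log p_j=\tfrac25\log(\hat g^*_{j+1}/\hat g_j^*)+O(\bar g_j^{1.1}).$$
Hence $j^{2/5}\Pi_j$ and $\Pi'_j$ have positive limits.

*Step 3: the linear forms.* In the rest of this proof write $g=\bar g_N$. Let $\upsilon$ and $\tau$ be the positive multiples of the differentials of $y_0$ and $\mu_0$ at $\theta_*$ for which (3.1) implies
$$b^N\Pi_N\,y_0\,g^{-2/3}\to t,\qquad b^{2N}\Pi'_N\,\mu_0\,g^{-1/3}\to s. \tag{7.6}$$
This is possible because $\Pi_Ng^{-2/3}$ is asymptotic to a multiple of $N^{4/15}$, and $g^{-1/3}$ to a multiple of $N^{1/3}$. The nonlinear terms in $y_0$ and $\mu_0$ do not matter, since
$$|\theta-\theta_*|^2=O(b^{-2N}g^{8/15})=o(b^{-2N}g^{1/3}).$$
The two forms are independent by Step 1. Finally, $\partial_K\nu_0$ is negative and of order $R^{-2}$, while $\partial_K\lambda_0$ is at most of order $R^{-4}$. Hence $\tau(0,1)<0$ for large $R$.

*Step 4: all but the last steps.* Let $m$ be the least integer with $b^{-m}\le g^{1/2}$, and let $N'=N-m$. Thus $m=O(\log N)$. Put $\tilde y_j=y_j/(b^j\Pi_j)$ and $\tilde\mu_j=\mu_j/(b^{2j}\Pi'_j)$.

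Suppose that, up to some $j<N'$,
$$\tilde y_i=O(b^{-N}g^{4/15}),\qquad\tilde\mu_i=O(b^{-2N}g^{1/3}).$$
Then $\sum_{i\le j}|d_i|=O(g^{7/6})$, so $\theta\in\mathcal D_j$ and (7.5) applies. Summing (7.5) gives
$$\tilde y_{j+1}-\tilde y_0=O(b^{-N-m}g^{-1/15})=o(b^{-N}g^{4/15}),$$
$$\tilde\mu_{j+1}-\tilde\mu_0=-\sum_{i\le j}\big(48\gamma_i+O(\bar g_i^{0.05})\big)\frac{\Pi_i^2\tilde y_i^2}{\Pi'_{i+1}}+o(b^{-2N}g^{1/3}).$$
Now $\sum_{i<N'}\Pi_i^2\sim5N\Pi_N^2=O(g^{-1/5})$. The two assumed bounds therefore propagate to $N'$, provided the constant in the first is fixed before the constant in the second.

Since $48\gamma\cdot5N\sim1/(5g)$, (7.6) gives the asymptotics of $y_{N'}$ and $\mu_{N'}$. By (7.1) and (7.3), these differ from $\lambda_{N'}$ and $\nu_{N'}$ by $O(g^{1.9})$. We obtain
$$\lambda_{N'}=(t+o(1))\,b^{-m}g^{2/3},\qquad\nu_{N'}=(s-t^2/5+o(1))\,b^{-2m}g^{1/3}. \tag{7.7}$$
In addition, $g_{N'}\sim g$, $|z_{N'}|\le(2+o(1))g^{0.95}$ and $q_{N'}=O(g^{1.9})$.

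*Step 5: the last steps.* For $0\le i\le m$ put $\chi_i=g^{0.95}+g^{1/3}b^{-2i}$, and note that $g^{2/3}b^{-i}\le\chi_i$. Suppose that for $i<i'\le m$ the pair at scale $N-i'$ is admissible and $|v_{N-i'}|\le3\chi_{i'}$. Proposition 6.4 then gives $q_{N-i'}=O(\chi_{i'}^2)$ and $\|Q_{N-i'}\|=O(g^{1/6})$ for $i\le i'\le m$. Moreover,
$$v_{N-i}-T^{m-i}v_{N'}=-\sum_{i<i'\le m}T^{i'-i}v'_{N-i'} .$$
We bound the components of the right side.

- By Proposition 6.4(b), the $\nu$ and $z$ components are $O\big(\sum b^{2(i'-i)}\chi_{i'}^2\big)=O(b^{-2i}g^{2/3})$.
- By parts (a) and (b) together, $\lambda'_{N-i'}=O(\min(\chi_{i'}^2,g^{5/6}))=O(g^{1.9}+g^{3/4}b^{-2i'})$. So the $\lambda$ component is $O(b^{-i}g^{3/4})$.
- By part (a), the first component is $O(mg^{7/6})=o(g)$.

With (7.7), these bounds continue the induction while $i\ge1$, and at $i=0$ they give the stated limits. On the torus the couplings are the same and the activities obey the same recursive bounds. ∎

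## 8. Proof of Theorem 3.1

We begin with a reduction and a representation that serve for both main theorems.

It suffices to argue along subsequences. Put $l_n=L_n$ in the case of Theorem 3.1. We may choose $N=N(n)$ so that $\ell_N/l_n$ tends to a limit $\eta>0$ that is as small as we please. The coordinates at the lengths $\ell_N$ are $(\eta^2s,\eta t,\eta^{5/2}k)$, and their polynomial $\mathcal L'$ satisfies
$$\mathcal L'(\eta^{1/2}r)=\eta^3\mathcal L(r).$$
Since $\bar m(\ell_N)\sim\eta^{-1/2}\bar m(l_n)$, we may assume that $l_n=\ell_N$, that $L\ge128\ell_N$, and that $|s|,|t|,|k|$ are small.

In Theorem 3.1 the number of blocks $|\Lambda|=(L/\ell_N)^3$ is now constant, and we must obtain the limit density $e^{-|\Lambda|\mathcal L}$. In Theorem 3.2(a), $|\Lambda|\to\infty$. We work at scale $N$ and omit the index.

Define $c_R$ by $\bar m(\ell_N)\sim aM_N/\kappa(\theta_*)$. Then $k_n=ah_n\ell^3M/\kappa$ tends to $k$. Let $\zeta'$ be a Gaussian field with covariance $C_1+\dots+C_N$, independent of $\xi$. Let $\mathbb P$ be the probability measure on triples $(r,\xi,\zeta')$ proportional to
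$$e^{k_n|\Lambda|r}Z_0(Mr+\xi+\zeta')\,dr\,P(d\xi)\,P(d\zeta').$$
We write $\mathbb E$ for its expectation and keep $E$ for Gaussian expectations.

On the nonzero modes, the covariances of $\xi$ and $\zeta'$ add up to $(-\Delta)^{-1}$. Shifting $Mr$ by the spatial average of $\zeta'$ shows that $\phi=Mr+\xi+\zeta'$ has the law in Lemma 2.1. The same shift shows that this average is normal under $\mathbb P$, with mean $O(1/(\ell M))$ and variance $O(\ell^2/L^3)$. It is therefore negligible compared with $M$. By Lemma 2.1,
$$\frac{S_L}{L^3\bar m(\ell)}=(1+o(1))\,r+o(1), \tag{8.1}$$
where the last term tends to 0 in every $L^p$.

By (6.7), the law of $(r,\xi)$ under $\mathbb P$ is proportional to
$$e^{k_n|\Lambda|r}Z_N(\varphi)\,dr\,P(d\xi),\qquad\varphi=Mr+\xi,\qquad Z_N=Z[v_N,Q_N]>0. \tag{8.2}$$
By Proposition 7.3, $\|Q_N\|\to0$. Also, $V[v_N]$ has the form in Lemma 6.2, with $a'\to0$ and with the other coefficients converging to those of $\mathcal L(r)+kr$.

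Now let $|\Lambda|$ be constant. Since $\xi$ has spatial average zero, $\Sigma(\Lambda)\ge|\Lambda|r^2$ at the field $\varphi$. Lemma 6.1 gives $EG(\Lambda,\varphi)\le2e^{-|\Lambda|r^2}$ for large $n$. By Lemma 6.2,
$$I^\Lambda=O\big(e^{\Gamma(\Lambda)/4-2\Sigma(\Lambda)}\big),\qquad Z_N-I^\Lambda=O(\|Q_N\|)\,G(\Lambda,\varphi).$$
By Lemma 6.1, $\|\xi\|_\Lambda/M\to0$ in probability and $I^\Lambda$ is uniformly integrable. Hence
$$e^{k_n|\Lambda|r}EZ_N(Mr+\xi)\to e^{-|\Lambda|\mathcal L(r)}$$
for each $r$, and the left side is $O(e^{-r^2/2})$ uniformly in $n$. Dominated convergence and (8.1) complete the proof. ∎

## 9. Proof of Theorem 3.2

We keep the notation of Section 8, now with $|\Lambda|\to\infty$ at an arbitrary rate. We first show that $\varphi/M$ is locally close to $\mathcal M$, and then that $\varphi$ is close to its spatial average. Three published results are used.

- *The Gaussian correlation inequality* [20]. For a centered Gaussian measure on a finite-dimensional space, the probability of an intersection of symmetric closed convex sets is at least the product of their probabilities.
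- *The Kotecký–Preiss theorem* [14]. Suppose that weights on connected polymers satisfy $\sum_{X\text{ touching }B}|w(X)|e^{|X|}\le\varepsilon\le1$ for each block $B$. Then the sum of $\prod w(X_i)$ over sets of mutually nontouching polymers is nonzero and has a logarithm of modulus at most $\varepsilon|\Lambda|$.
- *The infrared bound* [12]. On an even torus, a field with weight $e^{(1+z)(\phi,\Delta\phi)/2}$ times a product of identical single-site measures satisfies $\mathbb E|\hat\phi(p)|^2\le1/((1+z)\Omega(p))$ for $p\ne0$. Here the Fourier transform is unitary.

Let $\mathcal L_*=\min\mathcal L\le0$. By the reduction in Section 8, we may assume that $\mathcal M\subset[-\frac14,\frac14]$ and $|k|\le\frac12$. Fix a small $\eta>0$. All estimates below hold for large $n$.

*Step 1: a lower bound on the normalization.* Since $Z_N>0$, we may restrict (8.2) to the event that $r$ is within $\eta$ of a fixed point of $\mathcal M$ and that $\|\xi\|_B\le\eta M$ for every block. By Lemma 6.1 and the Gaussian correlation inequality, the second condition has probability at least $(1-\epsilon^2/\eta^2)^{|\Lambda|}$.

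On this event,
$$e^{k_n|\Lambda|r}I^\Lambda\ge e^{-|\Lambda|(\mathcal L_*+C\eta)},\qquad|Q_N(X)|\,I^{-X}\le\|Q_N\|\,e^{|X|}A^{-(|X|-8)_+}.$$
The Kotecký–Preiss theorem gives $Z_N\ge I^\Lambda e^{-o(|\Lambda|)}$. Therefore
$$\int e^{k_n|\Lambda|r}EZ_N(\varphi)\,dr\ge e^{-|\Lambda|(\mathcal L_*+C\eta)}. \tag{9.1}$$

*Step 2: local concentration.* Fix $\eta_0>0$ and put $f(r)=(\operatorname{dist}(r,\mathcal M)^2-\eta_0)_+$. There is $\varepsilon_0\in(0,1/8]$, independent of $\eta$, such that $\mathcal L-\varepsilon_0f\ge\mathcal L_*$. Put
$$Y(B)=\exp\Big[\ell^{-3}\sum_{x\in B}\big(k_n\varphi_x/M+\varepsilon_0f(\varphi_x/M)\big)\Big].$$
The function $\mathcal L-\varepsilon_0f$ grows like $r^6$, and the coefficients of $V[v_N]$ converge. So there is $\eta'\in(0,1/4)$ such that, for all fields,
$$I(B)Y(B)\le F(B):=e^{-\mathcal L_*+\eta+\Gamma(B)-\eta'\Sigma(B)} .$$
Also $G(B,\varphi)Y(B)\le e\,F(B)$, because $k_nr+\varepsilon_0f(r)-r^2\le1-r^2/4$. It follows that
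$$Z_N\prod_BY(B)\le\prod_BF(B)\cdot\exp\Big(\|Q_N\|\sum_{X\text{ connected}}e^{|X|}A^{-(|X|-8)_+}\Big)=e^{o(|\Lambda|)}\prod_BF(B).$$
Integrate this bound, using Lemma 6.1 for $\Gamma(\Lambda)$ and the inequality $\Sigma(\Lambda)\ge|\Lambda|r^2$. Division by (9.1) gives
$$\mathbb E\exp\Big[\varepsilon_0\ell^{-3}\sum_xf(\varphi_x/M)\Big]\le e^{C\eta|\Lambda|}.$$
By Jensen's inequality and translation invariance, $\varepsilon_0\mathbb Ef(\varphi_0/M)\le C\eta$. Letting first $\eta$ and then $\eta_0$ tend to 0, we obtain
$$\mathbb E\operatorname{dist}(\varphi_0/M,\mathcal M)^2\to0. \tag{9.2}$$

*Step 3: from local to global.* The density of $\mathbb P$ depends only on $\phi$ and on the zero modes. Given $\phi$, the nonzero modes of $\xi$ therefore have their Gaussian conditional law. That is, $\hat\xi(p)$ has mean $\pi_N\hat\phi(p)$ and variance $\pi_N(1-\pi_N)/\Omega(p)$.

The infrared bound applies to $\phi$ by Lemma 2.1. It gives $\mathbb E|\hat\xi(p)|^2\le2\pi_N/\Omega(p)$. By Lemma 6.1,
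$$\mathbb E(\varphi_0/M-r)^2=M^{-2}\,\mathbb E\xi_0^2\le2\epsilon^2\to0 .$$
Together with (9.2) and (8.1), this proves part (a).

*Step 4: infinite volume.* The pressure is convex in $h$. Hence it is differentiable on a dense set, and $m(\theta,\cdot)$ is right-continuous. Choose points of differentiability $h_n'>h_n$ so close to $h_n$ that the coordinates are unchanged and
$$m(\theta_n,h_n')-m(\theta_n,h_n)=o(\bar m(l_n)).$$
For fixed $n$, differentiability and the exponential Chebyshev inequality imply that $S_L/L^3\to m(\theta_n,h'_n)$ in probability as $L\to\infty$. Since $S_L/L^3$ is bounded, the convergence also holds in mean square.

Choose $L_n\ge nl_n$ so large that the root-mean-square difference is $o(\bar m(l_n))$. Part (a), applied to $(\theta_n,h'_n)$ and $L_n$, now gives part (b). ∎

## References

[1] Adams, S., Kotecký, R. and Müller, S. (2016). Strict convexity of the surface tension for non-convex potentials. arXiv:1606.09541.

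[2] Bauerschmidt, R. (2013). A simple method for finite range decomposition of quadratic forms and Gaussian fields. *Probab. Theory Related Fields* **157**.

[3] Bauerschmidt, R., Lohmann, M. and Slade, G. (2020). Three-dimensional tricritical spins and polymers. *J. Math. Phys.* **61**.

[4] Biskup, M., Chayes, L. and Crawford, N. (2006). Mean-field driven first-order phase transitions in systems with long-range interactions. *J. Stat. Phys.* **122**.

[5] Brézin, E. and Zinn-Justin, J. (1985). Finite size effects in phase transitions. *Nuclear Phys. B* **257**.

[6] Brydges, D. C. (2009). Lectures on the renormalisation group. In *Statistical Mechanics*, IAS/Park City Math. Ser. **16**.

[7] Brydges, D. C., Mitter, P. K. and Scoppola, B. (2003). Critical $(\Phi^4)_{3,\epsilon}$. *Comm. Math. Phys.* **240**.

[8] Brydges, D. C. and Slade, G. (2015). A renormalisation group method. V. A single renormalisation group step. *J. Stat. Phys.* **159**.

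[9] Brydges, D. and Yau, H.-T. (1990). Grad $\phi$ perturbations of massless Gaussian fields. *Comm. Math. Phys.* **129**.

[10] Costeniuc, M., Ellis, R. S. and Otto, P. T.-H. (2007). Multiple critical behavior of probabilistic limit theorems in the neighborhood of a tricritical point. *J. Stat. Phys.* **127**.

[11] Ellis, R. S., Machta, J. and Otto, P. T.-H. (2010). Asymptotic behavior of the finite-size magnetization as a function of the speed of approach to criticality. *Ann. Appl. Probab.* **20** 2118–2161.

[12] Fröhlich, J., Simon, B. and Spencer, T. (1976). Infrared bounds, phase transitions and continuous symmetry breaking. *Comm. Math. Phys.* **50**.

[13] Gunaratnam, T. S., Krachun, D. and Panagiotis, C. (2024). Existence of a tricritical point for the Blume–Capel model on $\mathbb Z^d$. *Probab. Math. Phys.* **5**.

[14] Kotecký, R. and Preiss, D. (1986). Cluster expansion for abstract polymer models. *Comm. Math. Phys.* **103**.

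[15] Lawrie, I. D. and Sarbach, S. (1984). Theory of tricritical points. In *Phase Transitions and Critical Phenomena* **9**. Academic Press.

[16] Lohmann, M. (2018). Critical exponent for the magnetization of the weakly coupled $\phi^4_4$ model. arXiv:1810.13138.

[17] Michta, E., Park, J. and Slade, G. (2023). Boundary conditions and universal finite-size scaling for the hierarchical $|\varphi|^4$ model in dimensions 4 and higher. arXiv:2306.00896.

[18] Moueddene, L., Fytas, N. G. and Berche, B. (2024). Critical and tricritical behavior of the $d=3$ Blume–Capel model: Results from small-scale Monte Carlo simulations. arXiv:2410.01710.

[19] Park, J. (2025). Torus scaling limits and the plateau of the critical weakly coupled $|\varphi|^4$ model in $d\ge4$. arXiv:2511.06321.

[20] Royen, T. (2014). A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. *Far East J. Theor. Stat.* **48**.

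[21] Stephen, M. J., Abrahams, E. and Straley, J. P. (1975). Logarithmic corrections to the mean-field theory of tricritical points. *Phys. Rev. B* **12**.

[22] Wegner, F. J. and Riedel, E. K. (1973). Logarithmic corrections to the molecular-field behavior of critical and tricritical systems. *Phys. Rev. B* **7**.
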